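\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Nm{Nm}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\sn{sn}
\def\bQ{{\mathbf Q}} \def\bZ{{\mathbf Z}} \def\bF{{\mathbf F}}
\def\bC{{\mathbf C}} \def\bA{{\mathbf A}} \def\bP{{\mathbf P}}
\def\cO{{\mathcal O}} \def\cM{{\mathcal M}} \def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}} \def\cC{{\mathcal C}}
\def\rH{{\rm H}} \def\rP{{\rm P}} \def\rO{{\rm O}}
\def\Sh{{\rm Sh}} \def\trc{{\rm trc}} \def\dR{{\rm dR}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

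\title{A Honda--Tate theorem for cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which polynomials without cyclotomic factors are
$L$-functions of smooth cubic fourfolds over a given finite field. The result
is unconditional, holds in every characteristic, and involves no extension of
the ground field. We obtain a similar criterion for general polynomials with
cyclotomic part $1-T^2$, and we realize all admissible transcendental
$L$-functions of degree at most $20$ after a finite extension. The cubics are
found by reducing CM points on an orthogonal Shimura variety, chosen so that
the reciprocity law provides a descent datum on the reduction.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a prime power $q=p^a$, and consider a smooth cubic fourfold
$Y\subset\bP^5$ over $\bF_q$. For $\ell\neq p$ let
$\rP_\ell(Y)\subset\rH^4(Y_{\bar\bF_q},\bZ_\ell(2))$ be its primitive
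cohomology, which has rank $22$. Then
\[
 Z(Y/\bF_q,T)^{-1}=L(Y/\bF_q,q^2T)\prod_{i=0}^4(1-q^iT),
\]
where
\[
 L(Y/\bF_q,T):=\det(1-T\Frob,\,\rP_\ell(Y))\in\bQ[T].
\]
Removing the cyclotomic factors from $L$ leaves its transcendental part
$L_\trc$. We ask, as Honda and Tate did for abelian varieties, which
polynomials arise in this way.

\begin{definition}
A polynomial $S\in1+T\bQ[T]$ of degree $2d>0$ is \emph{$q$-admissible} if
\begin{enumerate}
\item its complex roots lie on the unit circle;
\item it has no cyclotomic factor;
\item its coefficients lie in $\bZ[1/p]$;
\item its Newton polygon at $p$ joins $(0,0)$, $(h,-a)$, $(2d-h,-a)$ and
 $(2d,0)$, for some $1\le h\le d$;
\item it is a power $Q^e$ of an irreducible $Q\in\bQ[T]$, and exactly one
 irreducible factor of $Q$ over $\bQ_p$ has negative slope.
\end{enumerate}
\end{definition}

Apart from the bound $d\le10$, these are the conditions that Taelman
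\cite{Tae16} found for K3 surfaces. For cubic fourfolds the degree $22$ is
possible, and there is then one more constraint.

\begin{theorem}\label{thm:necessary}
Let $Y$ be a smooth cubic fourfold over $\bF_q$, and put
$S=L_\trc(Y/\bF_q,T)$. Then either $S=1$ or $S$ is $q$-admissible. If
$\deg S=22$, then moreover
\begin{enumerate}\setcounter{enumi}{5}
\item $qS(-1)$ is a square, and $qS(1)$ is three times a square.
\end{enumerate}
\end{theorem}

This theorem is essentially known. The admissibility is proved as in
\cite{Tae16}, and (6) is a variant of results of Elsenhans--Jahnel \cite{EJ}
and Taelman \cite{Tae17}. Our main theorem says that in degree $22$ nothing
else is needed.

\begin{theorem}\label{thm:main}
Let $S$ be a $q$-admissible polynomial of degree $22$ satisfying {\rm(6)}.
Then there is a smooth cubic fourfold $Y$ over $\bF_q$ with
$L(Y/\bF_q,T)=S$.
\end{theorem}

The group $\rO(22)$ has two components. Theorem \ref{thm:main} concerns
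general elements of the identity component. An element of the other component
has eigenvalues $1$ and $-1$, and here a condition of a different kind
appears, at the prime $3$.

\begin{theorem}\label{thm:odd}
Assume $p\neq3$. Let $S$ be an irreducible $q$-admissible polynomial of degree
$20$, and suppose that each of the integers $qS(1)$ and $qS(-1)$ has odd
valuation at some prime $\ge7$. Then $(1-T^2)S$ is the $L$-function of a
smooth cubic fourfold over $\bF_q$ if and only if
\begin{enumerate}\setcounter{enumi}{6}
\item $qS(1)$ is a square in $\bQ_3$, or $S$ has an irreducible factor over
 $\bQ_3$ whose roots reduce to $1\in\bar\bF_3$ and are permuted by
 $z\mapsto z^{-1}$.
\end{enumerate}
\end{theorem}

If the field may be extended, then admissibility suffices in all degrees below
$22$.

\begin{theorem}\label{thm:extension}
Let $\prod_{i=1}^{2d}(1-\gamma_iT)$ be $q$-admissible, with $d\le10$. Then for
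some $n>0$ there is a smooth cubic fourfold $Y$ over $\bF_{q^n}$ with
$L_\trc(Y/\bF_{q^n},T)=\prod_{i=1}^{2d}(1-\gamma_i^nT)$.
\end{theorem}

For K3 surfaces, the counterpart of Theorem \ref{thm:extension} is the main
result of \cite{Tae16}. It assumes semi-stable reduction, a hypothesis that
Ito \cite{Ito} removed under restrictions on $p$. Taelman asked whether the
field extension can be avoided, and suggested that hyperk\"ahler varieties
might help; see \cite{KS,Tae20,AS} for further work on K3 surfaces. For cubic
fourfolds there are the census over $\bF_2$ of Auel, Kulkarni, Petok and
Weinbaum \cite{AKPW}, and the necessary conditions of Auel and Petok
\cite{AP}, who raise the Honda--Tate problem for the associated K3 categories.
We know of no earlier result that produces cubic fourfolds with a prescribed
zeta function.

As in \cite{Tae16}, we start from a Hodge structure with complex
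multiplication by a field containing a root $\gamma$ of $S$. The difference is
that we choose the integral lattice to be stable under $\gamma$, in a suitable
sense also at $p$. A lift of the $q$-Frobenius then fixes the corresponding
point of the moduli space, so that the reduction descends to $\bF_q$. In place
of semi-stable reduction we use the following description of the moduli space,
which is made precise in \S\ref{sec:period}.

\begin{theorem}\label{thm:period}
For every prime $p$, the period map identifies the moduli space of smooth
cubic fourfolds with level structure over $\bZ_{(p)}$ with the complement, in
the integral canonical model of an orthogonal Shimura variety, of the closure
of the special divisors of discriminant $2$ and $6$.
\end{theorem}

Over $\bC$ this is due to Voisin, Laza and Looijenga
\cite{Voisin,Laza,Looijenga}. For odd $p$, Madapusi Pera \cite[\S5.13]{MP15}
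showed that the integral period map is \'etale.

\begin{remark}
Suppose $p\equiv1\bmod3$, and write $4p=u^2+3v^2$. The polynomial
\[
 1+(2-u^2/p)\,T^{11}+T^{22}
\]
is $p$-admissible with $h=11$, and it satisfies (6). So it is the $L$-function
of a smooth cubic fourfold over $\bF_p$. The variety of lines on this cubic is
a hyperk\"ahler fourfold whose $\rH^2$ has slopes $10/11$, $1$ and $12/11$,
which no K3 surface has. In the same way, Theorems \ref{thm:main} and
\ref{thm:odd} give hyperk\"ahler fourfolds over $\bF_q$ with prescribed
Frobenius eigenvalues on $\rH^2$.
\end{remark}

\begin{remark}
We do not obtain a classification of all zeta functions of cubic fourfolds.
Polynomials whose cyclotomic part is neither $1$ nor $1-T^2$, and those
excluded in Theorem \ref{thm:odd}, lead to questions about definite lattices
without roots, which are not studied here. Nor do we address the field
extension for K3 surfaces themselves.
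\end{remark}

\section{Constraints on zeta functions of cubic fourfolds}

\subsection{Recap on periods in characteristic zero}\label{subsec:recap}
The primitive cohomology of a smooth complex cubic fourfold is isometric to
\[
 \Lambda=E_8^{\oplus2}\oplus U^{\oplus2}\oplus A_2,
\]
an even lattice of signature $(20,2)$ and determinant $3$. Put
$V=\Lambda\otimes\bQ$ and $\hat\Lambda=\Lambda\otimes\hat\bZ$. A subscript
$\ell$ denotes $\ell$-adic completion. A \emph{root} is an
$r\in\hat\Lambda$ with $r^2=2$, or with $r^2=6$ and $r\in3\hat\Lambda^\vee$.

Let $G={\rm SO}(V)$, and let $X$ be the space of isotropic lines
$\omega\subset V_\bC$ with $\omega\cdot\bar\omega<0$. Let $\Sh$ be the
canonical model over $\bQ$ of the Shimura variety of $(G,X)$, at infinite
level. If $G^\sharp\subset\rO(V)(\bA_f)$ is the subgroup of elements whose
determinant lies in $\{\pm1\}\subset\bA_f^\times$, then
\[
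 \Sh(\bC)=G(\bQ)\backslash\big(X\times G(\bA_f)\big)
 =\rO(V)\backslash\big(X\times G^\sharp\big).
\]
By the functoriality of canonical models, the right action of $G^\sharp$ is
defined over $\bQ$. Let $K\subset G^\sharp$ consist of the elements that
preserve $\hat\Lambda$ and act trivially on $\Lambda^\vee/\Lambda$.

Let $\Sh'\to\Sh$ be the cover attached to $G'={\rm GSpin}(V)$. Let
$C(\Lambda)$ be the Clifford algebra, in which $r\circ r=r^2/2$, and put
$K'=G'(\bA_f)\cap C(\hat\Lambda)^\times$. The stack $[\Sh'/K']$ carries the
Kuga--Satake abelian scheme $A$, whose first homology is the local system
defined by $C(\Lambda)$. Left multiplication embeds $\Lambda$ in
$\End C(\Lambda)$, compatibly with Hodge structures \cite[\S3]{MP16}.

For $y=[\omega,c]\in\Sh(\bC)$ we record the rational Hodge classes as
\[
 N(y):=c^{-1}\{r\in V\mid r\cdot\omega=0\}\subset V\otimes\bA_f.
\]
If $y'\in\Sh'(\bC)$ lies over $y$, then $N(y)$ consists of those elements of
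$V\otimes\bA_f$ that act on the rational Tate module of $A_{y'}$ through
$\End(A_{y'})\otimes\bQ$. Hence
\begin{equation}\label{eq:N}
 N(yc)=c^{-1}N(y),\qquad N(\sigma y)=N(y)
\end{equation}
for $c\in G^\sharp$ and $\sigma\in\Aut\bC$. The points $y$ for which $N(y)$
contains a root form a divisor $\cC\subset[\Sh/K]$. It is the union of
Hassett's divisors $\cC_2$ and $\cC_6$.

Let $\cM$ be the stack of smooth cubic fourfolds over $\bZ$, that is, the
quotient by ${\rm PGL}_6$ of the complement of the discriminant in $\bP^{55}$.

\begin{theorem}[Voisin, Laza, Looijenga, Madapusi Pera]\label{thm:charzero}
The period map is an isomorphism $\cM_\bQ\to[\Sh/K]\setminus\cC$ of stacks
over $\bQ$. It identifies $\rP_\ell$ with the local system defined by the
action of $K$ on $\Lambda_\ell$.
\end{theorem}

\begin{proof}
Over $\bC$ see \cite{Voisin,Laza,Looijenga} and \cite[Ch.~6]{Huy}. The descent
to $\bQ$ is in \cite[\S5.13]{MP15}. It is stated there on the double cover
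defined by $K\cap G(\bA_f)$, but the compatibility with the covering
involution can be checked over $\bC$.
\end{proof}

\subsection{The spinor norm of Frobenius}
We write $\alpha\sim\beta$ if $\alpha/\beta$ is a square in the field at hand.
The spinor norm $\sn$ is normalized so that the reflection in $r$ has spinor
norm $r^2/2$.

\begin{lemma}\label{lem:det}
Let $\theta$ be an isometry of a quadratic space $B$ in characteristic $0$,
and put $S(T)=\det(1-T\theta)$. If $S(1)S(-1)\neq0$, then
$\det B\sim S(1)S(-1)$ and $\sn(\theta)\sim S(-1)$.
\end{lemma}

\begin{proof}
The form $(z,z')\mapsto(\theta-\theta^{-1})z\cdot z'$ is alternating and
non-degenerate. So $\dim B$ is even and $\det B\cdot\det(\theta-\theta^{-1})$
is a square, which gives the first claim. The second is Zassenhaus' formula
$\sn(\theta)\sim\det\frac{1+\theta}2$, see \cite{Zas}.
\end{proof}

The next proposition is the analogue of a result of \cite{Tae17} for K3
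surfaces.

\begin{proposition}\label{prop:spinor}
Let $Y$ be a smooth cubic fourfold over $\bF_q$ and let $\ell\neq p$. Then
Frobenius acts on $\rP_\ell(Y)$ with spinor norm $q$.
\end{proposition}

\begin{proof}
Let $\chi$ be the spinor norm of the monodromy representation of $\rP_\ell$ on
$\cM_{\bZ[1/\ell]}$. We show that $\chi$ is the cyclotomic character modulo
squares. As $\cM$ is normal, this can be checked on $\cM_\bQ$, and hence on
$[\Sh/K]$. The geometric monodromy is generated by Picard--Lefschetz
reflections in vectors with $r^2=2$, so $\chi$ factors through $\Gal_\bQ$.

Since $\Lambda$ contains $U$, the similitude character $\nu$ maps $K'$ onto
$\hat\bZ^\times$. So $[\Sh'/K']$ is geometrically connected, and we may
compute $\chi$ there. On this stack the monodromy lifts to $K'$, and $\chi$ is
its composite with $\nu$, modulo squares. By the reciprocity law for the
connected components of $\Sh'$, that composite is the cyclotomic character or
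its inverse.
\end{proof}

\subsection{Proof of Theorem \ref{thm:necessary}, and necessity of (7)}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Assume $S\neq1$. Conditions (1)--(3) follow from the Weil conjectures. For (4)
and (5) we argue as in \cite[\S1]{Tae16}. By Kronecker's theorem, every
irreducible factor of $S$ over $\bQ$ has a negative slope at $p$. The
primitive part of $\rH^4_{\rm crys}(Y)(2)$ has Hodge slopes $-1,0,1$ with
multiplicities $1,20,1$. Its Newton polygon is symmetric, has integral
vertices, and lies on or above the Hodge polygon \cite{Mazur}. So the part of
negative slope has rank $h$ and slope $-1/h$ for some $h$, which gives (4).

Over $\bar\bF_p$ this part is a simple isocrystal, and its endomorphisms form
a division algebra. The $q$-Frobenius is one of them, so it has an irreducible
minimal polynomial over $\bQ_p$. Any two irreducible factors of $S$ therefore
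have a common root, and (5) follows.

If $\deg S=22$, then Lemma \ref{lem:det} and Proposition \ref{prop:spinor}
give $S(-1)\sim q$ and $S(1)S(-1)\sim3$ in $\bQ_\ell$ for all $\ell\neq p$,
and hence in $\bQ$. This is (6).
\end{proof}

\begin{proof}[Proof that {\rm(7)} is necessary in Theorem \ref{thm:odd}]
Suppose $L(Y/\bF_q,T)=(1-T^2)S$. Let $\theta$ be the Frobenius on
$\rP_3(Y)\cong\Lambda_3$, and let $w_\pm$ be eigenvectors with eigenvalues
$\pm1$. Lemma \ref{lem:det} and Proposition \ref{prop:spinor} give
\[
 q\sim S(-1)\,w_-^2/2,\qquad 3\sim S(1)S(-1)\,w_+^2w_-^2
\]
in $\bQ_3$, so that $w_+^2\sim6qS(1)$.

There is an orthogonal decomposition $\Lambda_3=\Lambda'\oplus\Lambda''$ with
$\theta-1$ topologically nilpotent on $\Lambda'$ and invertible on
$\Lambda''$. As $\theta$ acts trivially on the discriminant group, $\Lambda''$
is unimodular. If $S$ has no factor as in (7), then the orthogonal complement
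of $w_+$ in $\Lambda'\otimes\bQ_3$ is hyperbolic. So $V_3$ and
$\langle w_+^2\rangle$ have the same second residue in the Witt group of
$\bF_3$. But $\Lambda_3$ is the sum of $\langle6\rangle$ and a unimodular
lattice. Hence $w_+^2\sim6$, and $qS(1)$ is a square in $\bQ_3$.
\end{proof}

\section{The period map in mixed characteristic}\label{sec:period}

\subsection{Integral models}
Let $N$ range over the sufficiently divisible integers prime to $p$. Let
$K(N)$ be the kernel of $K\to\rO(\Lambda/N)$, and put $\Sh_N=\Sh/K(N)$. The
component $K_p$ of $K(N)$ at $p$ is the discriminant kernel in
${\rm SO}(\Lambda_p)$. The lattice $\Lambda_p$ is self-dual for $p\neq3$, and
its discriminant group has order $p$ for $p=3$. We need the following facts.
For (a) and (b) see \cite{Kisin,MP16}, and \cite{KMP} for $p=2$.
\begin{enumerate}
\item[(a)] $\Sh_N$ has a flat, separated, regular model $\cS_N$ of finite type
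 over $\bZ_{(p)}$, with geometrically normal special fiber. The transition
 maps are finite \'etale, and the actions of $K$ and $G(\bA_f^p)$ on $\Sh/K_p$
 extend to $\cS=\varprojlim\cS_N$. If $B$ is a pro-\'etale cover of a smooth
 $\bZ_{(p)}$-scheme, then every map $B_\bQ\to\cS$ extends to $B$.
\item[(b)] The corresponding models $\cS'_N$ for $G'$ are finite \'etale covers
 of the $\cS_N$. They are finite over Siegel moduli schemes, and $A$ extends to
 an abelian scheme over them. In particular, CM points extend to
 $\bar\bZ_p$-points.
\item[(c)] Every connected component of $\cS_N$ has connected special fiber.
 This holds for $\cS'_N$ by \cite[Cor.~4.1.11]{MP19}, and hence for $\cS_N$ by
 (b).
\end{enumerate}
Let $\cZ_N\subset\cS_N$ be the closure of the inverse image of $\cC$, and let
$\cZ\subset\cS$ be the inverse image of $\cZ_N$.

The stack $\cM$ is a smooth separated Deligne--Mumford stack over $\bZ$, and
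its coarse space is affine by geometric invariant theory
\cite{Benoist,Seshadri}. In every characteristic the general cubic fourfold
has no non-trivial automorphisms \cite{MM} and is ordinary \cite{Illusie}.
Since $\rP/N$ is a local system on $\cM_{\bZ_{(p)}}$, the pull-back of $\Sh_N$
to $\cM_\bQ$ extends to a finite \'etale cover $\cM_N$ of $\cM_{\bZ_{(p)}}$.
Applying (a) on \'etale charts of $\cM$, we extend the period map to
\[
 \iota\colon\cM_N\to\cS_N.
\]
The precise statement of Theorem \ref{thm:period} is that \emph{$\iota$ is an
open immersion with image $\cS_N\setminus\cZ_N$.}

\subsection{Ordinary arcs are not contracted}

\begin{lemma}\label{lem:torelli}
Let $Y$ be a smooth cubic fourfold over a field, and let $\xi\in\rH^1(T_Y)$ be
non-zero. Then $\xi\colon\rH^2(\Omega^2_Y)\to\rH^3(\Omega^1_Y)$ is non-zero.
\end{lemma}

\begin{proof}
By Serre duality we may instead consider
$\xi\colon\rH^1(\Omega_Y^3)\to\rH^2(\Omega_Y^2)$. Under the isomorphisms
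$\Omega_Y^3\cong T_Y(-3)$ and $\Omega_Y^2\cong(\wedge^2T_Y)(-3)$, this is the
wedge product with $\xi$. Let $\epsilon\in\rH^1(T_Y(-3))$ be the class of the
normal bundle sequence. Up to sign, $\xi\mapsto\xi\wedge\epsilon$ is the
connecting map of
\[
 0\to(\wedge^2T_Y)(-3)\to\Omega^3_{\bP^5}(3)|_Y\to T_Y\to0,
\]
where we have used $\wedge^2T_{\bP^5}\cong\Omega^3_{\bP^5}(6)$. The middle
term has no $\rH^1$, because $\rH^1(\bP^5,\Omega^3(3))$ and
$\rH^2(\bP^5,\Omega^3)$ vanish. So the connecting map is injective.
\end{proof}

\begin{lemma}\label{lem:arc}
Let $\Spec\bar\bF_p[[t]]\to\cM_N$ be a map whose closed fiber $Y$ is ordinary,
and whose composite with $\iota$ is constant. Then its tangent vector
$\xi\in\rH^1(T_Y)$ is zero.
\end{lemma}

\begin{proof}
Lift the map to $R=W(\bar\bF_p)[[t]]$, and lift the resulting point of $\cS_N$
to $\cS'_N(R)$. Let $H$ be the $\rH^4_\dR$ of the cubic over $R$, with its
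connection $\nabla$.

We first show that $H[1/p]$ has a horizontal basis. The abelian scheme $A_R$
is constant modulo $p$, so by crystalline cohomology $\rH^1_\dR(A_R)$ has a
horizontal basis. Over $\bC$, the local system defined by $V$ is a direct
summand of $\End\rH^1(A)$. By the Riemann--Hilbert correspondence, the
primitive de Rham cohomology of the universal cubic is a direct summand of
$\End\rH^1_\dR(A)$, as an algebraic vector bundle with connection. The
inclusion and the retraction can be chosen over a number field. So $H[1/p]$
becomes a direct summand of a trivial connection after a finite extension of
the constants, and therefore it is trivial.

Next we use the structure of ordinary crystals \cite[\S1.3]{Deligne81}. Let
$\varphi$ be the Frobenius lift on $R$ with $\varphi(t)=t^p$. By Mazur's
theorem \cite{Mazur}, the $\varphi$-linear Frobenius of $H$ has the form
$p\Phi$, and $\Phi$ kills ${\rm Fil}^2\subset H/p$. There are direct summands
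$H_0\subset H_1\subset H$ of ranks $1$ and $22$, stable under $\nabla$ and
$\Phi$, such that $(H_0,\Phi)$ and $(H_1/H_0,\Phi/p)$ are constant unit root
crystals. Modulo $p$ this filtration is opposite to the Hodge filtration.

Let $e_0$ be a horizontal generator of $H_0$ fixed by $\Phi$. Take a member of
a horizontal basis of $H_1/H_0$ fixed by $\Phi/p$, and lift it to an
$e_1\in H_1$ whose reduction lies in ${\rm Fil}^2$. Then
\[
 \nabla e_1=\eta\,e_0,\qquad\Phi e_1=pe_1+pu\,e_0,
\]
for some $u\in R$ and $\eta=\sum_{n\ge1}c_nt^n\,dt/t$. As $\Phi$ is
horizontal, we have $\varphi^*\eta=p\eta+p\,du$. Comparing coefficients of
$t^{pn}$ gives
\[
 c_{pn}\equiv\varphi(c_n)\pmod p.
\]
The formal horizontal section $e_1-(\sum c_nt^n/n)\,e_0$ lies in $H[1/p]$, by
the first step. So the $c_n/n$ are bounded, and $p$ divides $c_{p^j}$ for
large $j$. Hence $p$ divides $c_1$.

The class of $c_1e_0$ in $\rH^3(\Omega^1_Y)$ is the image under $\xi$ of the
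class of $e_1$ in $\rH^2(\Omega^2_Y)$. These classes span $\rH^2(\Omega^2_Y)$,
so $\xi=0$ by Lemma \ref{lem:torelli}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:period}}

\begin{proof}
By Lemma \ref{lem:arc}, no curve in the ordinary locus is contracted by
$\iota$. So $\iota$ maps each generic point of the special fiber of $\cM_N$ to
a generic point of the special fiber of $\cS_N$. The stabilizer at such a
point is trivial. The two local rings are discrete valuation rings with the
same fraction field, hence they are equal. Thus $\iota$ is \'etale in
codimension one. Both sides are regular, so the non-\'etale locus is locally
defined by one Jacobian determinant. It must be empty.

The diagonal of $\iota$ is now finite \'etale. It is an isomorphism over
$\bQ$, and hence everywhere. So $\iota$ is an \'etale monomorphism, that is,
an open immersion.

In particular $\cM_N$ is a scheme. It is finite over the coarse space of
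$\cM_{\bZ_{(p)}}$, so it is affine, and its complement in $\cS_N$ has pure
codimension one. By Theorem \ref{thm:charzero} the horizontal components of
the complement make up $\cZ_N$. By (a) and (c), a vertical component would be
the whole special fiber of a connected component of $\cS_N$. This is
impossible, since every connected component of $\cM_N$ surjects onto
$\cM_{\bZ_{(p)}}$.
\end{proof}

\section{Reduction of CM points}

\subsection{CM data}
Let $E$ be a CM field and $E_0$ its maximal totally real subfield. For
$\lambda\in E_0^\times$ put
\[
 b_\lambda(z,z')=\tr_{E/\bQ}(\lambda z\bar z').
\]

\begin{definition}
A \emph{CM datum for $q$} consists of
\begin{enumerate}
\item[(i)] a CM field $E$, a place $v$ of $E$ above $p$, and a $\gamma\in E$
 with $\gamma\bar\gamma=1$ and $|\Nm_{E_v/\bQ_p}\gamma|_p=q$, which is a unit
 at all finite places other than $v$ and $\bar v$;
\item[(ii)] a positive definite quadratic space $W$ over $\bQ$, with an
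 isometry $g$ of finite order;
\item[(iii)] a $\lambda\in E_0^\times$ that is negative at exactly one real
 place, and an isometry $V\cong(E,b_\lambda)\oplus W$.
\end{enumerate}
\end{definition}

Every $q$-admissible $S=Q^e$ is of the form $\det_\bQ(1-T\gamma,E)$ for a
triple as in (i). Indeed, a reciprocal root $\gamma$ generates a CM field
which has a unique place with $|\gamma|>1$, and one takes for $E$ a CM
extension of degree $e$ in which this place has a unique extension $v$. See
\cite[\S4]{Tae16}, where the bound on the degree plays no role in this step.
The value of $|\Nm_{E_v/\bQ_p}\gamma|_p$ is read off from (4).

For the rest of this section we fix a CM datum. Let $\gamma^\flat$ be the
finite id\`ele of $E$ with component $1$ at $v$ and $\bar v$, and with
component $\gamma$ elsewhere. Put
\begin{equation}\label{eq:k}
 k:=\gamma^\flat\oplus g\in G^\sharp.
\end{equation}
Choose $\tau\colon E\to\bC$ with $\tau(\lambda)<0$. The $\tau$-eigenline
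$\omega\subset E\otimes\bC$ lies in $X$, and defines a CM point
$x=[\omega,1]$ of $\Sh$. We identify $\bC$ with $\bar\bQ_p$ in such a way that
$\tau$ induces $v$. By (b), the point $x$ has a reduction
$\bar x\in\cS(\bar\bF_p)$.

\subsection{Descent to $\bF_q$}

\begin{lemma}\label{lem:reciprocity}
There is a $\sigma\in\Gal(\bar\bQ_p/\bQ_p)$, acting on $\bar\bF_p$ as the
$q$-Frobenius or its inverse, such that $\sigma x=xk$.
\end{lemma}

\begin{proof}
The Hodge structure $\omega$ factors through the torus
$\{z\in E^\times\mid z\bar z=1\}$. By the reciprocity law that defines the
canonical model \cite[\S3]{Deligne71}, an element $\sigma\in\Gal_E$ with Artin
image $s$ satisfies
\[
 \sigma x=[\omega,(s/\bar s)^{\delta}],
\]
where $\delta=\pm1$ depends only on conventions. Take $\sigma$ in the Weil
group of $E_v$, with Artin image $s=\gamma^{-\delta}\in E_v^\times$. Since
$|\Nm_{E_v/\bQ_p}\gamma|_p=q$, it acts on $\bar\bF_p$ as claimed. We have
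$(s/\bar s)^\delta=\gamma^{-1}\gamma^\flat$. Multiplying on the left by
$\gamma\oplus g\in\rO(V)$, which fixes $\omega$, gives
$\sigma x=[\omega,k]$.
\end{proof}

\begin{proposition}\label{prop:descent}
Let $c\in G(\bA_f^p)$. If $c^{-1}kc\in K$ and $\bar xc\notin\cZ$, then there
is a smooth cubic fourfold over $\bF_q$ with $L$-function
\[
 {\det}_\bQ(1-T\gamma,E)\cdot\det(1-Tg,W).
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:period}, the point $xc$ defines a smooth cubic fourfold
$Y$ over $\bar\bZ_p$, together with isometries $\Lambda_\ell\to\rP_\ell(Y)$
for $\ell\neq p$. The identity $\sigma(xc)=(xc)(c^{-1}kc)$ gives an
isomorphism $\sigma^*Y\cong Y$ over $\bar\bQ_p$, under which these isometries
differ by $c^{-1}kc$. It extends over $\bar\bZ_p$, as $\cM$ is separated.

On the special fiber $\bar Y$ we obtain an element of ${\rm PGL}_6(\bar\bF_p)$
that identifies $\bar Y$ with its conjugate under the $q$-Frobenius. By Lang's
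theorem it becomes the identity after a change of coordinates. Then $\bar Y$
is defined over $\bF_q$, and its Frobenius acts on $\rP_\ell(\bar Y)$ by a
conjugate of $k_\ell^{\pm1}=(\gamma\oplus g)^{\pm1}$. An isometry and its
inverse have the same characteristic polynomial, so the sign is irrelevant.
\end{proof}

\subsection{Avoiding the special divisors}
For $c\in G(\bA_f^p)$ put $\Lambda^c=V\cap c\hat\Lambda$.

\begin{proposition}\label{prop:roots}
There is a finitely generated $\bZ_{(p)}$-submodule $M\subset W$ such that
\begin{enumerate}
\item $r^2\in2\bZ_{(p)}$ for all $r\in M$;
\item if $c\in G(\bA_f^p)$ and $\bar xc\in\cZ$, then $M\cap\Lambda^c[1/p]$
 contains an $r$ with $r^2\in\{2,6\}$;
\item if $k\in K$, then $gM=M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $y\in\Sh(\bar\bQ_p)$ a \emph{lift} if it reduces to $\bar x$. Let
$M\subset V\otimes\bA_f^p$ be the $\bZ_{(p)}$-span of the prime-to-$p$
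components $r^p$, where $y$ runs over the lifts and $r$ over the elements of
$N(y)$ with $r_p\in\Lambda_p$.

Choose a $\bar\bZ_p$-point $x'$ of $\varprojlim\cS'_N$ over $x$, and let $A_0$
be the special fiber of $A_{x'}$. We have
$W\subset N(x)\subset\End(A_0)\otimes\bQ$. By \'etaleness, every lift $y$ is
the image of a point $y'$ with the same reduction as $x'$. So every $r$ as
above defines an element of $\End(A_{y'})\otimes\bZ_{(p)}$, and hence of
$\End(A_0)\otimes\bZ_{(p)}$. This embeds $M$ in $\End(A_0)\otimes\bZ_{(p)}$.
Thus $M$ is finitely generated, and (1) follows from $r\circ r=r^2/2$.

Let $\ell\neq p$. By Lemma \ref{lem:reciprocity}, for sufficiently divisible
$n$ the $q^n$-Frobenius of $A_0$ acts by conjugation on $V_\ell$ as
$k_\ell^{\pm n}=\gamma^{\pm n}\oplus1$. It also commutes with $\End(A_0)$. As
$\gamma$ is not a root of unity, the image of $M$ in $V_\ell$ lies in
$W_\ell$. Since $\End(A_0)\otimes\bQ_\ell$ acts faithfully on the rational
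Tate module, we get $M\subset W$.

Suppose $\bar xc\in\cZ$. As $\cZ_N$ is flat over $\bZ_{(p)}$ and $\cS\to\cS_N$
is pro-\'etale, there is a lift $y$ such that $yc$ lies over $\cC$. By
\eqref{eq:N} there is an $r\in N(y)$ such that $c^{-1}r$ is a root. Then $r^p$
is the vector required in (2).

Finally, suppose $k\in K$. If $y$ is a lift, then so is $\sigma(y)k^{-1}$, and
$N(\sigma(y)k^{-1})=kN(y)$ by \eqref{eq:N}. Since $k$ acts on $W$ as $g$, this
proves (3).
\end{proof}

\section{Existence of lattices stable under Frobenius}\label{sec:lattices}

We now construct CM data for which $k$ lies in $K$. This is close to the
problem of finding isometries of even unimodular lattices with a given
characteristic polynomial, posed by Gross and McMullen \cite{GM}. The passage
from local to global and the argument at odd primes are adapted from the
solution of Bayer-Fluckiger and Taelman \cite{BT}.

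\subsection{From local to global}

\begin{lemma}\label{lem:global}
Let $E$ be a CM field and $W$ a positive definite quadratic space over $\bQ$.
Suppose given $\lambda_\ell\in E_{0,\ell}^\times$ for all primes $\ell$,
almost all of them units, with
$(E_\ell,b_{\lambda_\ell})\oplus W_\ell\cong V_\ell$. Then there is a
$\lambda\in E_0^\times$, negative at exactly one real place, such that
$\lambda/\lambda_\ell$ is a norm from $E_\ell$ for every $\ell$. It satisfies
$(E,b_\lambda)\oplus W\cong V$.
\end{lemma}

\begin{proof}
Choose $\lambda_\infty$ negative at exactly one real place, so that the
hypothesis also holds for $\ell=\infty$. Write $E=E_0(\sqrt\Delta)$. The forms
$b_{\lambda_\ell}$ and $b_1$ have the same determinant, and their Hasse
invariants differ by the corestriction of the quaternion algebra
$(\lambda_\ell,\Delta)$, see \cite[Thm.~4.3]{BCM}. So the Hasse invariants of
$V$ and $(E,b_1)\oplus W$ differ at $\ell$ by
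$\sum_{u\mid\ell}{\rm inv}_u(\lambda_\ell,\Delta)$, where $u$ runs over places
of $E_0$. Both spaces are defined over $\bQ$, so the sum over all places $u$
vanishes. By class field theory for $E/E_0$, there is a global $\lambda$ with
the given local norm classes. The last claim is the Hasse--Minkowski theorem.
\end{proof}

\subsection{Local lattices}
Let $S$ be $q$-admissible, choose $(E,v,\gamma)$ for $S$, and put
$D_\pm=qS(\pm1)$. These are positive integers. We consider two cases.
\begin{enumerate}
\item[(I)] $S$ is as in Theorem \ref{thm:main}, and $W=0$.
\item[(II)] $S$ is as in Theorem \ref{thm:odd} and satisfies (7). The space
 $W$ has an orthogonal basis $w_+,w_-$ with $w_+^2=6D_+$ and $w_-^2=2D_-$, and
 $gw_\pm=\pm w_\pm$.
\end{enumerate}
In both cases Lemma \ref{lem:det} shows that
$(E_\ell,b_{\lambda_\ell})\oplus W_\ell$ has dimension $22$ and determinant
$3$, whatever the choice of $\lambda_\ell$. Formula \eqref{eq:k} defines an
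isometry $k_\ell$ of this space. We call a lattice in it \emph{good} if it is
isometric to $\Lambda_\ell$, is stable under $k_\ell$, and $k_\ell$ acts
trivially on its discriminant group.

Write $E_p=E_v\times E_{\bar v}\times E_p^\circ$, and put
$E_\ell^\circ=E_\ell$ for $\ell\neq p$. Let $S_\ell\in\bZ_\ell[T]$ be the
characteristic polynomial of $\gamma$ on $E_\ell^\circ$. The norms of
$\gamma\mp1$ from $E_v$ and from $E_{\bar v}$ have absolute values $q$ and
$1$. So for all $\ell$ we have
\begin{equation}\label{eq:ord}
 \ord_\ell D_\pm=\ord_\ell S_\ell(\pm1).
\end{equation}
On $E_v\times E_{\bar v}$ we always take for $\lambda_p$ a generator of the
inverse different. Then $\cO_v\times\cO_{\bar v}$ is a sum of hyperbolic
planes on which $k_p$ acts trivially. It remains to deal with
$E_\ell^\circ\oplus W_\ell$.

\begin{lemma}\label{lem:oddprime}
For odd $\ell$ there is a $\lambda_\ell$ for which a good lattice exists. It
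can be taken to be a unit for almost all $\ell$.
\end{lemma}

\begin{proof}
For each place $u\mid\ell$ of $E_0$, let $\lambda_u$ generate the inverse
different of $E_{0,u}/\bQ_\ell$. If $u$ is unramified in $E$, then $\cO_{E,u}$
is unimodular, and $u$ contributes an even number to $\ord_\ell S_\ell(\pm1)$.

Suppose that $u$ ramifies in $E$, with residue field $\kappa$. Then $\gamma$
reduces to a sign $\epsilon\in\kappa$, which we call the sign of $u$. The
element $\gamma-\bar\gamma$ has odd valuation, and hence so has
$\gamma-\epsilon$. So the contribution of $u$ to $\ord_\ell S_\ell(\epsilon)$
has the parity of $[\kappa:\bF_\ell]$, and its contribution to
$\ord_\ell S_\ell(-\epsilon)$ is zero. The discriminant group of $\cO_{E,u}$
is isomorphic to $\kappa$, and $\gamma$ acts on it by $\epsilon$. Its
$\bF_\ell$-valued form is $\tr_{\kappa/\bF_\ell}(\mu zz')$ for some
$\mu\in\kappa^\times$. By changing $\lambda_u$ by a unit, we can give this
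form either determinant in $\bF_\ell^\times/\bF_\ell^{\times2}$.

In case (II), rescale $w_\pm$ so that $\ord_\ell w_\pm^2\in\{0,1\}$. Consider
the lattice $\cO_{E,\ell}$ in case (I), and
$\cO_{E,\ell}\oplus\bZ_\ell w_+\oplus\bZ_\ell w_-$ in case (II). Its
discriminant group is an orthogonal sum $B_+\oplus B_-$ of quadratic spaces
over $\bF_\ell$, and $k_\ell$ acts on $B_\pm$ by $\pm1$. By \eqref{eq:ord},
together with (6) or the choice of $w_\pm^2$, we have
\[
 \dim B_-\equiv0,\qquad\dim B_+\equiv\ord_\ell3\pmod2.
\]

We claim that $B_-$ can be made hyperbolic, and $B_+$ Witt equivalent to the
discriminant form of $\Lambda_\ell$. If there is a ramified place of sign
$\epsilon$, then we can adjust the determinant of $B_\epsilon$ to achieve
this. If there is none, then $\ord_\ell D_\epsilon$ is even and
$\dim B_\epsilon\le1$. So $B_\epsilon=0$ is already as required, unless
$\ell=3$ and $\epsilon=+$.

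In that remaining situation we are in case (II), and $B_+$ is the discriminant
form of $\bZ_3w_+$. If $D_+$ is a square in $\bQ_3$, then this is the
discriminant form of $\langle6\rangle$, as required. Otherwise it is the other
form of dimension one, and (7) provides an inert place $u$ at which $\gamma$
reduces to $1$. Multiply $\lambda_u$ by a uniformizer. This adds to $B_+$ the
trace of an anisotropic plane over the residue field of $u$, a space of even
dimension which is not hyperbolic. The Witt class of $B_+$ is then the right
one, and the claim is proved.

Maximal isotropic subspaces of $B_+$ and $B_-$ now define a $k_\ell$-stable
overlattice, with trivial action on its discriminant group. It has the rank,
determinant and discriminant form of $\Lambda_\ell$, so it is good.
\end{proof}

At the prime $2$ we use the invariant form of a hypergeometric group
\cite{BH}. The \emph{discriminant} of a space of dimension $2m$ is $(-1)^m$
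times its determinant. Even unimodular $\bZ_2$-lattices are classified by rank
and discriminant, and $\Lambda_2$ has discriminant $-3$.

\begin{lemma}\label{lem:two}
There is a $\lambda_2$ for which a good lattice exists.
\end{lemma}

\begin{proof}
If $S$ is reducible, then we are in case (I) and $S=Q^{11}$ with $Q$
quadratic. By (6) we have $\bQ(\gamma)=\bQ(\sqrt{-3})$. So $E/E_0$ is
unramified above $2$, and $\cO_{E,2}$ is good if $\lambda_2$ generates the
inverse different of $E_{0,2}$.

Assume that $S$ is irreducible. Then $E_2^\circ=\bQ_2[T]/(S_2)$, and every
non-degenerate $\gamma$-invariant symmetric form on it is some $b_\lambda$. It
suffices to find such a form and an even unimodular $k_2$-stable lattice in
$E_2^\circ\oplus W_2$.

Put $f=(T^2-1)S_2$, of degree $2m$ say. Choose a monic $P\in\bZ_2[X]$ of
degree $m$, irreducible modulo $2$, with $P(0)$ and $P'(0)$ odd. For example,
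lift the minimal polynomial of the inverse of a normal basis element of
$\bF_{2^m}$. Put $F=T^mP(T+T^{-1})$. As $T^{1-m}S_2$ is a polynomial of degree
$m-1$ in $T+T^{-1}$, the polynomials $F$ and $f$ are coprime modulo $2$. On
$\Gamma=\bZ_2[T]/(f)$, with the involution $\bar T=T^{-1}$, define
\[
 z\cdot z'=\tr\Big(z\bar z'\,\frac{F(T)}{Tf'(T)}\Big).
\]
This form is invariant under $T$. It is symmetric, since $F/(Tf')$ is fixed by
the involution. It is unimodular, since $1/f'$ generates the trace dual of
$\Gamma$ and $F/T$ is a unit. It is even, since the residue theorem gives
$T^i\cdot T^i=1-F(0)/f(0)=2$.

Let $\rho$ be the reflection in $1\in\Gamma$. Then $T\rho$ differs from $T$ by
a map of rank one, and
\[
 \frac{\det(X-T\rho)}{f(X)}
 =1+\sum_{f(\theta)=0}\frac{F(\theta)}{f'(\theta)(X-\theta)}
 =\frac{F(X)}{f(X)}.
\]
By Lemma \ref{lem:det}, the discriminant of $\Gamma$ is
\[
 (-1)^mF(1)F(-1)=P(2)P(-2)\equiv P(0)^2-4P'(0)^2\equiv-3\pmod8.
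\]
The vectors $z_\pm=(T\pm1)S_2$ satisfy $Tz_\pm=\pm z_\pm$ and
$z_\pm^2=2S_2(\pm1)F(\pm1)$. So by \eqref{eq:ord} we have
$\ord_2z_\pm^2=\ord_2(2D_\pm)$. The orthogonal complement of $z_+$ and $z_-$
in $\Gamma\otimes\bQ_2$ is $E_2^\circ$.

In case (II), scale the form by a unit so that $z_-^2=2D_-$. Comparing
discriminants gives $z_+^2\sim6D_+$. So $\Gamma$ is the lattice that we need.

In case (I) the valuations of $D_\pm$ are even. Write
$z_\pm=2^{j_\pm}y_\pm$ with $j_\pm\ge0$ and $y_\pm^2=2u_\pm$, where the
$u_\pm$ are units. As $S_2(1)\equiv S_2(-1)\bmod2$, we have $j_+=0$ if and
only if $j_-=0$. Both $\Gamma$ and $E_2^\circ$ have discriminant $-3$, so
$-u_+u_-$ is a square and $u_++u_-\equiv0\bmod8$. It follows that the vectors
$(y_+\pm y_-)/2$ span a $T$-stable even unimodular lattice. It contains the
primitive sublattice $S_2\Gamma\subset\Gamma$, which is spanned by
$(z_+\pm z_-)/2$. The discriminant quadratic forms of $S_2\Gamma$ and of its
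orthogonal complement in $\Gamma$ are anti-isometric, compatibly with $T$. So
the complement, which is a lattice in $E_2^\circ$, also has a $T$-stable even
unimodular overlattice.
\end{proof}

\begin{proposition}\label{prop:lattice}
In cases {\rm(I)} and {\rm(II)}, the data $(E,v,\gamma)$ and $(W,g)$ extend to
a CM datum with $k\in K$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:global}, \ref{lem:oddprime} and \ref{lem:two}, there is a
$\lambda$ such that $(E,b_\lambda)\oplus W$ is isometric to $V$ and has a good
lattice at every prime. The sum of $\cO_E$ and a $g$-stable lattice in $W$ is
good at almost all primes. Modifying it at the others gives a lattice that is
good everywhere. It lies in the genus of $\Lambda$, which has only one class
\cite[Cor.~1.13.3]{Nikulin}. Choose the isometry with $V$ so that it maps this
lattice to $\Lambda$.
\end{proof}

\section{Existence of cubic fourfolds with given $L$-function}

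\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the CM datum of Proposition \ref{prop:lattice} in case (I). Since $W=0$,
Proposition \ref{prop:roots} shows that $\bar x\notin\cZ$. Proposition
\ref{prop:descent}, with $c=1$, gives a smooth cubic fourfold over $\bF_q$
with $L$-function $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
We have seen that (7) is necessary. Assume that it holds, and take the CM
datum of Proposition \ref{prop:lattice} in case (II). By Proposition
\ref{prop:descent} it is enough to show that $\bar x\notin\cZ$.

Otherwise, by Proposition \ref{prop:roots}, the even $g$-stable lattice
$M\cap\Lambda[1/p]$ contains an $r$ with $r^2\in\{2,6\}$. The numbers
$n_\pm=(r\pm gr)^2$ are even non-negative integers with sum $8$ or $24$. Now
$r\pm gr$ is a rational multiple of $w_\pm$, so by the hypothesis on $D_\pm$
each $n_\pm$ is divisible by a prime $\ge7$. Hence $n_\pm\in\{0,14,22\}$. No
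two of these numbers have sum $8$ or $24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
Let $S$ be the given polynomial, and choose $(E,v,\gamma)$ for $S$. We first
complete this to a CM datum with $g=1$, along the lines of \cite[\S3]{Tae16}.
If $d\le9$, then any $\lambda$ with the required signs will do. Indeed, a
rational quadratic space embeds in another as soon as it does so over the
reals and the codimension is at least $3$.

If $d=10$, take $W=\langle2,\,6S(1)S(-1)\rangle$, so that
$(E_\ell,b_{\lambda_\ell})\oplus W_\ell$ has determinant $3$. For almost all
$\ell$ it is isometric to $V_\ell$ with $\lambda_\ell=1$. If some place of
$E_0$ above $\ell$ does not split in $E$, then $\lambda_\ell$ can be chosen to
give either Hasse invariant, by the formula in the proof of Lemma
\ref{lem:global}. If all of them split, then $b_{\lambda_\ell}$ is hyperbolic.
In that case $S(1)S(-1)\sim1$ and $W_\ell\cong A_2\otimes\bQ_\ell$, and the
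sum is $V_\ell$ because $E_8\otimes\bQ_\ell$ is hyperbolic. So Lemma
\ref{lem:global} applies.

Let $M$ be as in Proposition \ref{prop:roots}, and let $\Sigma$ be the finite
set of $r\in M\cap\Lambda[1/p]$ with $r^2\in\{2,6\}$. For a large prime
$\ell\neq p$, the lattice $\Lambda_\ell$ is the sum of the unimodular lattices
$\Lambda_\ell\cap E_\ell$ and $\Lambda_\ell\cap W_\ell$. Moreover, the latter
then contains a $w$ such that $w^2$ and all $w\cdot r$ with $r\in\Sigma$ are
units. Choose $z\in\Lambda_\ell\cap E_\ell$ with $z^2=-w^2$, and form the
neighbor
\[
 \Lambda'_\ell=\{r\in\Lambda_\ell\mid r\cdot(z+w)\in\ell\bZ_\ell\}
 +\bZ_\ell\,\frac{z+w}{\ell}.
\]
It is unimodular, so it equals $c\Lambda_\ell$ for some $c\in G(\bQ_\ell)$.
Since $z$ is primitive, we have
\[
 \Lambda'_\ell\cap W_\ell
 =\{r\in\Lambda_\ell\cap W_\ell\mid r\cdot w\in\ell\bZ_\ell\}.
\]
So $M\cap\Lambda^c[1/p]$ is contained in $M\cap\Lambda[1/p]$ and does not meet
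$\Sigma$. By Proposition \ref{prop:roots} we have $\bar xc\notin\cZ$.

The id\`ele $\gamma^\flat$ is a unit at every place, so $k$ lies in a compact
subgroup of $G(\bA_f)$. Hence $c^{-1}k^nc\in K$ for some $n>0$. Replacing
$\gamma$ by $\gamma^n$ gives a CM datum for $q^n$ with the same point $x$, and
Proposition \ref{prop:descent} yields a smooth cubic fourfold over $\bF_{q^n}$
with $L$-function $(1-T)^{22-2d}\prod_i(1-\gamma_i^nT)$.
\end{proof}

\end{document}
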